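\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\THH}{{\rm THH}}
\newcommand{\HH}{{\rm HH}}
\newcommand{\TC}{{\rm TC}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\cyc}{{\rm cyc}}
\newcommand{\ini}{{\rm in}}
\newcommand{\on}{\text{ on }}
\newcommand{\ds}{{/\kern-3pt/}}
\newcommand{\un}{\underline}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
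\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Cycles with a fixed modulus]{A spectral sequence for cycles with a fixed modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{algebraic cycle, modulus, $K$-theory, topological cyclic homology}
\subjclass[2020]{Primary 14C25; Secondary 19E15, 19D55}

\begin{abstract}
We determine the $K$-theory that is computed by the cycles with modulus of Binda-Kerz-Saito. Let $X$ be a regular noetherian scheme and $D$ an effective divisor with simple normal crossing support. We construct an integral Atiyah-Hirzebruch spectral sequence from the motivic cohomology with modulus $D$ to the $D$-th step of the adic filtration on the $K$-theory of $X$. The multiplicities of $D$ are fixed and arbitrary, and $X$ may have mixed characteristic.

The abutment is the relative $K$-theory of $(X,D)$ when $D$ is regular. In general, the two differ by an explicit piece of the topological cyclic homology of $D$.
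\end{abstract}

\maketitle

\section{Introduction}

Algebraic cycles with modulus are meant to describe relative $K$-groups in the way that Bloch's higher Chow groups describe the $K$-groups of a smooth variety. The subject began with the additive Chow groups of S. Bloch and H. Esnault \cite{BE}, which were developed in \cite{KL}, \cite{P} and \cite{R}. F. Binda, M. Kerz and S. Saito \cite{BS}, \cite{KS} then attached groups $\CH^q(X|D,n)$ to a scheme with an effective Cartier divisor. Sheafifying their cycle complex gives the motivic cohomology with modulus $H^i(X|D,\Z(q))$. A. Krishna and J. Park \cite{KP} proved vanishing theorems for $0$-cycles with modulus, and they guessed from the $K$-theory of the coordinate axes that $\CH^q(\A^2|\{t_1t_2=0\},n)=0$ for $n<2q-1$. Behind this guess lies the central problem of the subject: to construct an Atiyah-Hirzebruch spectral sequence from cycles with modulus, and to identify its abutment.

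Parts of such a relation are known. Iwasa and Kai constructed Chern classes from relative $K$-groups \cite{IK1}. They also compared $K_0(X,D)$ with $\CH^*(X|D,0)$, up to bounded torsion, when $X$ is regular and $D$ has an affine neighborhood \cite{IK2}. Higher $0$-cycles and relative Milnor $K$-theory are treated in \cite{Bi}, \cite{GK} and \cite{RS}. The spectral sequences of Krishna-Pelaez \cite{KPe} and Elmanto-Morrow \cite{EM} start from other cohomology theories.

We solve the problem in all degrees when $X$ is regular and $D=\sum_{j=1}^r m_jD_j$, where $\sum D_j$ is a simple normal crossing divisor and $m_j\geq 1$. The abutment is defined without cycles. Suppose first that $X=\Spec A$ and $D_j=V(\pi_j)$. The ideals $(\pi^a)$, $a\in\N^r$, filter $A$. Following Brun \cite{Br}, they therefore filter the topological Hochschild homology of $A$. Using the cyclotomic trace on multi-relative $K$-theory, we set
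\[
\Fil^DK(X):=\fib\Big(K(X;D_1,\dots,D_r)\to \TC\big(\Fil^{\one}\THH(A)/\Fil^{m}\THH(A)\big)\Big).
\]
This extends to all $X$ by descent (\S\ref{sec:error}). For a discrete valuation ring, $\pi_1\Fil^DK$ is the group of units congruent to $1$ modulo $\pi^m$. Our main result is the following.

\begin{thm}\label{thm:A}
Let $X$ be a regular scheme of dimension $d$, and let $D$ be an effective divisor with simple normal crossing support. For both the Zariski and the Nisnevich topology, there is a strongly convergent spectral sequence with
\[
E_2^{i,j}=H^{i-j}(X|D,\Z(-j)),
\]
whose abutment in degree $n=-i-j\geq 0$ is $\pi_n\Fil^DK(X)$. For every prime $\ell>n+2d+1$, it gives an isomorphism
\[
\pi_n\Fil^DK(X)_{(\ell)}\simeq\bigoplus_q H^{2q-n}(X|D,\Z(q))_{(\ell)}.
\]
Suppose that $X$ is affine and essentially of finite type over a field or a local ring, and that the $D_j$ are principal. Then the same holds with $\CH^q(X|D,n)$ in place of $H^{2q-n}(X|D,\Z(q))$.
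\end{thm}

There is no base field in the theorem, and no limit over the multiples of $D$. The next result says exactly how far the abutment is from relative $K$-theory.

\begin{thm}\label{thm:B}
There is a natural map $K(X,D)\to\Fil^DK(X)$. When $X=\Spec A$ and $D_j=V(\pi_j)$, its cofiber is $\TC(\Fil^m\THH(A/\pi^m))$. The map is an equivalence if $D=D_1$ is regular. In general, $\{K_n(X,ND)\}_N\to\{\pi_n\Fil^{ND}K(X)\}_N$ is an isomorphism of pro-groups.
\end{thm}

We can also compute the effect of raising the modulus by one.

\begin{thm}\label{thm:C}
Let $X=\Spec A$ be regular and essentially of finite type over a local ring, and let $D=V(\pi)$ be a regular divisor. For $a\geq 1$, there is a strongly convergent spectral sequence
\[
H_n\big(z^q(X|aD,\bullet)/z^q(X|(a+1)D,\bullet)\big)\Longrightarrow \pi_{n-1}\big(\THH(A/\pi)_{hC_a}\big).
\]
\end{thm}

For $A=\Z_{(p)}$, $\pi=p$ and $a=1$, the cycles live on affine spaces over $\Q$, and the abutment is B\"okstedt's $\THH_{*-1}(\mathbb{F}_p)$. For the multivariate additive higher Chow groups of \cite{KP}, where $D_m=\{t^m=0\}\subset\A^r_k$, we obtain:

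\begin{thm}\label{thm:D}
Let $k$ be a field. Then $\CH^q(\A^r_k|D_{\one},n)_{(\ell)}=0$ for all $q$, all $n$ and all primes $\ell>n+2r+1$. If ${\rm char}(k)=0$, then for every $m\geq\one$,
\[
\bigoplus_q\CH^q(\A^r_k|D_m,n)_{\Q}\simeq\bigoplus_{a\geq\one,\ a\not\geq m}\big(\Omega^n_{k[t]/\Z}/d\Omega^{n-1}_{k[t]/\Z}\big)_a ,
\]
where the subscript $a$ is the multidegree in $t_1,\dots,t_r$.
\end{thm}

This confirms the guess of \cite{KP} away from small primes. On the other hand, $K_1(\A^2_{\Q},D_{\one})\simeq\Q$ by \cite{DK}. So $\Fil^DK(X)$ cannot be replaced by $K(X,D)$ in Theorem \ref{thm:A}.

The proof has two independent halves. In \S\ref{sec:cycles} we define a spectrum $K(X|D)$ from the $K$-theory of cubes with supports of modulus $D$. In \S\ref{sec:layers} we show that the layers of its coniveau tower are the cycle complexes with modulus. In \S\ref{sec:fil} and \S\ref{sec:comp} we identify $K(X|D)$, locally, with the connective cover of $\Fil^DK(X)$. The first half works for every $D$. We do not identify the abutment when the support of $D$ has worse singularities.

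\vskip .2cm
\noindent\textbf{Conventions : } Schemes and commutative rings are noetherian of finite Krull dimension, except for polynomial rings in infinitely many variables. Schemes are separated. We write $K$ for non-connective $K$-theory. A spectrum is $\nu$-connective if its homotopy vanishes in degrees $<\nu$. We give $\N^r$ the product order and the basis $e_1,\dots,e_r$. We write $\one=(1,\dots,1)$ and $x^a=\prod_jx_j^{a_j}$. We assume $r\geq1$, but the $D_j$ may be empty.

\section{Cycles and $K$-theory with modulus}\label{sec:cycles}

We use $\square=\A^1$, with faces $y=0,1$ and boundary $y=\infty$. This is isomorphic to the cube $\mathbb{P}^1\setminus\{1\}$ of \cite{BS}. We count $\square^n$ among its own faces. An \emph{open face} is a face with its proper subfaces removed. A cubical object is a contravariant functor on the category generated by the face inclusions and the coordinate projections. We write $\partial_i^{\epsilon}$ for the restriction to $\{y_i=\epsilon\}$.

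\subsection{Basic lemmas}\label{sec:basic}

For a cubical spectrum $M$, let $|M|$ be its homotopy colimit. For a cubical abelian group, $|M|$ is the nondegenerate complex. Indeed, that complex is an exact functor which commutes with sums, and it takes the free object on $\square^n$ to the cellular chains of $[0,1]^n$. The spectral sequence $H_i(|\pi_jM|)\Rightarrow\pi_{i+j}|M|$ gives two facts that we use freely:
\begin{enumerate}
\item[(a)] If every $\pi_jM$ is acyclic, then $|M|=0$.
\item[(b)] If $M_n$ is connective for all $n$ and $\nu$-connective for $n<\nu$, then $|M|$ is $\nu$-connective.
\end{enumerate}
For cubical abelian groups $M$ and $M'$, a \emph{homotopy} is a family of maps $h:M_n\to M'_{n+1}$ that commute with the faces and degeneracies in the first $n$ coordinates. Up to sign, it is a chain homotopy between $\partial^0_{n+1}h$ and $\partial^1_{n+1}h$. It is a \emph{contraction} if these two maps are $0$ and the identity.

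\begin{lem}\label{lem:normal}
Let $M$ be a cubical abelian group which is also functorial for the maps $\mu_i:\square^{n+1}\to\square^n$ that multiply $y_i$ and $y_{i+1}$. Then every homology class of $M$ has a representative whose faces are all zero.
\end{lem}

\begin{proof}
This is standard. The nondegenerate complex is isomorphic to the subcomplex $N_n=\bigcap_i\ker\partial_i^0$. The maps $\partial^1_i$ and $\mu_i^*$ make $[n-1]\mapsto N_n$ an augmented simplicial abelian group. Apply the simplicial normalization theorem.
\end{proof}

For a polynomial $g=\sum g_\alpha y^\alpha$ and $\lambda\in\N^n$, let $\ini_\lambda g$ be the sum of the nonzero terms for which $\langle\lambda,\alpha\rangle$ is minimal.

\begin{lem}\label{lem:grobner}
Let $B$ be a regular ring and $\mathfrak b\subset B[y_1,\dots,y_n]$ an ideal of height $\geq q$. There is a finite set $G\subset\mathfrak b$ such that the ideal $(\ini_\lambda g)_{g\in G}$ has height $\geq q$ for every $\lambda\in\N^n$.
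\end{lem}

\begin{proof}
The ideal $\ini_\lambda\mathfrak b=(\ini_\lambda g)_{g\in\mathfrak b}$ defines the fiber over $t=0$ of the closure of $\{(y,t): t\neq0,\ t^\lambda y\in V(\mathfrak b)\}$. No component of this closure lies in $\{t=0\}$, so $\ini_\lambda\mathfrak b$ has height $\geq q$. It suffices to find $G$ such that $\ini_\lambda G$ generates $\ini_\lambda\mathfrak b$ for all $\lambda$.

After adding a variable of weight $0$, we may assume that $\mathfrak b$ is homogeneous. We use the compactness argument of \cite{Si}. For each monomial order, choose a finite homogeneous Gr\"obner basis. Buchberger's criterion over $B$ (\cite[\S4.2]{AL}) involves only finitely many comparisons of monomials. So the chosen set is a Gr\"obner basis for all orders in a neighborhood of the given one. The space of monomial orders is compact. Hence a finite union $G$ of these sets is a Gr\"obner basis for all orders.

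Given $\lambda$, order the monomials by degree, then by $-\lambda$, then lexicographically. A homogeneous $g\in\mathfrak b$ has a standard representation $g=\sum h_ig_i$ with $g_i\in G$. Taking the parts of lowest weight expresses $\ini_\lambda g$ in terms of the $\ini_\lambda g_i$.
\end{proof}

\subsection{Cycles with modulus}

Let $X$ be regular, let $D$ be an effective divisor, and let $U=X\setminus D$. A subset of $U\times\square^n$ is \emph{$q$-good} if, for every face $F$, its points in $U\times F$ have codimension $\geq q$ in $U\times F$. It is enough to check this on the open faces.

\begin{defn}[{\cite{BS}, \cite{KS}}]
A closed subset of $U\times\square^n$ \emph{has modulus $D$} if, for each of its components, $D\leq\sum_i\{y_i=\infty\}$ holds on the normalization of the closure in $X\times(\mathbb{P}^1)^n$. The codimension $q$ cycles whose support is $q$-good and has modulus $D$ form a cubical abelian group. Its nondegenerate complex is $z^q(X|D,\bullet)$. We set
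\[
\CH^q(X|D,n)=H_n(z^q(X|D,\bullet)),\qquad H^{2q-n}(X|D,\Z(q))=\mathbb{H}^{-n}(X,z^q(-|D,\bullet)).
\]
\end{defn}

Suppose $X=\Spec A$ and $D=V(f)$. For $I\subset\{1,\dots,n\}$ let $y_I=\prod_{i\in I}y_i$, with $y_\emptyset=1$. Let $R_n\subset A[y_1,\dots,y_n]$ be the $A$-subalgebra generated by all $fy_I$, and let $J_n\subset R_n$ be the ideal that they generate. The elements of $1+J_n$ are the admissible polynomials of \cite[\S4]{BS}. Note that $y_{n+1}J_n\subset J_{n+1}$.

\begin{lem}\label{lem:modulus}
A closed subset of $U\times\square^n$ has modulus $D$ if and only if it lies in $V(h)$ for some $h\in1+J_n$.
\end{lem}

\begin{proof}
We may assume that the subset $V$ is irreducible. An inequality of Cartier divisors on a normal scheme can be tested by valuations. So the modulus condition fails exactly when the function field of $V$ has a valuation with $|A|\leq1$ and $|f|\prod_i\max(1,|y_i|)<1$. These conditions say that $|R_n|\leq1$ and $|J_n|<1$. Such a valuation exists exactly when the closure of $V$ in $\Spec R_n$ meets $V(J_n)$.
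\end{proof}

We call a $U$-morphism $\phi:U\times\square^k\to U\times\square^n$ \emph{admissible} if $\phi^*(fy_I)\in J_k$ for all $I$. Then $\phi^*J_n\subset J_k$, so inverse images under $\phi$ preserve the modulus condition. The faces, the projections and the $\mu_i$ are admissible. Admissible maps are stable under composition and under $\phi\mapsto\phi\times{\rm Id}_\square$.

\subsection{The coniveau tower}\label{sec:tower}

We adapt the tower of \cite{FS} and \cite{L1} by setting
\[
K^{(q)}(X|D):=\big|\,n\mapsto\colim_WK(U\times\square^n\on W)\,\big|,\qquad K(X|D):=K^{(0)}(X|D).
\]
Here $W$ runs over the $q$-good closed subsets with modulus $D$. The group $\pi_0K(X|D)$ appears in \cite{IK2}. The terms are connective because $U$ is regular, and they vanish for $q>\dim X+n$. So $K^{(q)}(X|D)$ is $(q-\dim X)$-connective.

Taking lengths at the codimension $q$ points maps $K_0(U\times\square^n\on W)$ onto the group of codimension $q$ cycles on $W$. Let $\phi:U\times\square^k\to U\times\square^n$ be a $U$-morphism such that $\phi^{-1}W$ has codimension $\geq q$. Then $\phi^*$ descends to cycles. Indeed, $L\phi^*\mathcal{O}_V$ is the Koszul complex of the $n$ functions $y_i-\phi_i$ on $V\times\square^k$, and its Euler characteristic vanishes at local rings of dimension $<n$. On faces we get the usual restriction of cycles. So we have a cycle map
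\[
\cyc:K^{(q)}(X|D)/K^{(q+1)}(X|D)\to z^q(X|D,\bullet).
\]

\section{Layers of the coniveau tower}\label{sec:layers}

In this section $X=\Spec A$ is regular and $D=V(f)$. We prove that $\cyc$ is an equivalence. The main step is a localization theorem. Bloch \cite{Bl} and Levine \cite{L1} prove localization by subdividing the cube with monomial maps of large degree, and such maps destroy the modulus condition. We subdivide only in corners of the cube that are $f$-adically very small. The subdivision is chosen by Lemma \ref{lem:grobner}, as in the theory of tropical compactifications \cite{Te}.

\subsection{Subdivision of cubes}

Regard $f$ as a variable, and let $c_1,c_2,\dots$ be further variables. Let $\phi:\square^k\to\square^n$ be a polynomial map with coefficients in $\Z[f,c_1,\dots,c_e]$ for some $e$. We call $\phi$ \emph{generic} if it satisfies two conditions:
\begin{enumerate}
\item It is admissible over this ring.
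\item For every $q$ and every regular $\Z[f^{\pm1}]$-scheme $U$, inverse images under $U\times\A^e\times\square^k\to U\times\square^n$ take $q$-good sets to $q$-good sets.
\end{enumerate}
Condition (2) holds if, on each open face of the source, the map factors through a flat map to some $U\times F$.

Generic maps that factor through a face $F\subset\square^n$ form a cubical set. Let $C(F)$ be its nondegenerate chain complex, and let $C=C(\square^n)/\sum_{F\neq\square^n}C(F)$.

\begin{lem}\label{lem:generator}
The group $H_n(C)$ is infinite cyclic, generated by the identity map.
\end{lem}

\begin{proof}
Take finitely many generic maps to $F$, a coordinate $y_i$ that is not constant on $F$, and a variable $c$ that does not occur in these maps. Consider the map $\square^n\times\square\to\square^n$ that replaces $y_i$ by $c+t(y_i-c)$. It is generic: it is a projection on $\{t=1\}$, and elsewhere the new coordinate is a smooth function of $c$. If $\phi$ is generic, then so is $\phi\times{\rm Id}_\square$. Composing the two gives a homotopy that makes the $i$-th coordinate constant. Repeating this for the other coordinates shows that $C(F)$ has the homology of a point.

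The complexes $C(F)$ are spanned by subsets of a basis of $C(\square^n)$, and $C(F)\cap C(F')=C(F\cap F')$. The cellular chain complexes of the faces of $[0,1]^n$ have the same properties, and they map to the $C(F)$. The lemma follows by Mayer-Vietoris.
\end{proof}

For a face $F$, let $S(F)$ be the set of $i$ such that $y_i$ is constant on $F$. Let $\un\lambda=(\lambda_1,\dots,\lambda_k)$, $k\geq0$, be a sequence of nonzero vectors in $\N^{S(F)}\subset\N^n$. Fix $N\geq1$, and put $a_i=f^Nc_i$ and $b_i=f^Nc_{n+i}$. Define $\phi_{F,\un\lambda}:\square^k\times\square^{\dim F}\to\square^n$ by
\[
\phi_{F,\un\lambda}(t,x)_i=
\begin{cases}
a_i\prod_jt_j^{\lambda_{j,i}}&\text{if $y_i=0$ on $F$},\\
1-b_i\prod_jt_j^{\lambda_{j,i}}&\text{if $y_i=1$ on $F$},\\
a_i+(1-a_i-b_i)x_i&\text{if $i\notin S(F)$}.
\end{cases}
\]
Suppose that $N$ is at least as large as all entries of $\un\lambda$. Then the $i$-th coordinate is $0$, $1$ or $x_i$, plus an element of $R_{k+\dim F}$. So the map is admissible. On an open face, some coordinates are identically $0$ or $1$, and the others are smooth functions of independent variables $c$. So the map is generic.

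Let $H\subset\Z^n$ be finite. We call $\un\lambda$ and $\phi_{F,\un\lambda}$ \emph{$H$-adapted} if there are no $\eta\in H$ and $j,j'$ with $\langle\lambda_j,\eta\rangle<0<\langle\lambda_{j'},\eta\rangle$.

\begin{lem}\label{lem:adapted}
Given $H$, for $N$ large the identity map is homologous in $C$ to an integral combination of $H$-adapted maps.
\end{lem}

\begin{proof}
We list the faces of $\phi_{F,\un\lambda}$. The face $t_j=0$ is zero in $C$. The face $t_j=1$ deletes $\lambda_j$. The face $x_i=\epsilon$ replaces $F$ by $F\cap\{y_i=\epsilon\}$. So the symbols $(F,\un\lambda)$ with $\un\lambda$ adapted span a complex $C^H$ that does not depend on $N$.

Filter $C^H$ by $\dim F$. The associated graded complex is a sum over the faces $F$. The summand for $F=\square^n$ is $\Z$ in degree $n$. For $F\neq\square^n$, the hyperplanes $\eta^\perp$, $\eta\in H$, cut $\R^{S(F)}_{\geq0}$ into finitely many closed rational cones. The summand for $F$ is, up to a shift, the augmented ordered chain complex of the union of the full simplices on the nonzero lattice points of these cones. This cover by simplices has the same nerve as the cover of $\{\lambda\in\R^{S(F)}_{\geq0}:\sum_i\lambda_i=1\}$ by the corresponding convex polytopes. So the union is contractible, and the summand is acyclic.

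Hence $C^H$ has a cycle $\gamma$ in which $(\square^n,\emptyset)$ has coefficient $1$. For $N$ large it gives a cycle in $C$. By Lemma \ref{lem:generator}, this cycle is homologous to a multiple of the identity. To find the multiple, put $f=1$ and all $c_i=1/3$. This maps $C$ to the singular cubical chains of $(\R^n,\R^n\setminus\{z\})$, where $z=(1/2,\dots,1/2)$. The cubes with $F\neq\square^n$ miss $z$. The remaining cube and the identity both have degree $1$ at $z$. So the multiple is $1$.
\end{proof}

\begin{lem}\label{lem:closure}
Let $W\subset U\times\square^n$ be locally closed and $q$-good. There is a finite set $H$ such that, for every $H$-adapted $\phi=\phi_{F,\un\lambda}$, the closure of $\phi^{-1}W$ in $U\times\A^{2n}\times\square^{k+\dim F}$ is $q$-good.
\end{lem}

\begin{proof}
For a face $E$, let $p_E:U\times\square^n\to U\times E$ be the coordinate projection. Let $W^+$ be the closure of $\bigcup_Ep_E^{-1}(W\cap(U\times E))$. It has codimension $\geq q$. Let $W'$ be the closure of $\phi^{-1}(W^+)\cap\{t_1\cdots t_k\neq0\}$.

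We claim that $\phi^{-1}W\subset W'$. Let $z\in\phi^{-1}W$, and let $Q$ be the set of $j$ with $t_j(z)=0$. Let $E\supset F$ be the face for which $S(E)$ is the support of $\sum_{j\in Q}\lambda_j$. Then $\phi(z)\in U\times E$, and $p_E\circ\phi$ does not involve the $t_j$ with $j\in Q$. So the affine space through $z$ in these directions maps into $W^+$. This proves the claim.

It remains to choose $H$ so that $W'$ is $q$-good. There are finitely many $F$, so we may treat one at a time. Replace $y_i$ by $1-y_i$ whenever $y_i=1$ on $F$. Apply Lemma \ref{lem:grobner} to the ideal of $W^+$. Let $H$ contain all differences of two exponents that occur in the same $g\in G$.

For $g\in G$, choose an exponent $\alpha$ of $g$ on which $\sum_j\lambda_j$ is minimal. As $\un\lambda$ is adapted, each $\lambda_j$ is minimal on $\alpha$. So
\[
g'=\phi^*(g)\prod_jt_j^{-\langle\lambda_j,\alpha\rangle}
\]
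is a polynomial, and it vanishes on $W'$. Consider an open face on which $t_j=0$ exactly for $j\in Q$. Put $\lambda=\sum_{j\in Q}\lambda_j$, and let $\phi'$ be obtained from $\phi$ by substituting $1$ for these $t_j$. On this open face, $g'$ is a unit times $\phi'^*(\ini_\lambda g)$, and $\phi'$ is a smooth map to $U\times\square^n$. So the common zeros of the $g'$ have codimension $\geq q$ there.
\end{proof}

\subsection{Localization}

A \emph{family of supports} $\Psi$ is a sequence of subsets $\Psi_n\subset U\times\square^n$, stable under specialization, such that $\phi^{-1}\Psi_n\subset\Psi_k$ for all admissible $\phi$. The union of the closed subsets with modulus $D$ is such a family. We call it $\Phi$. For families $\Psi'\subset\Psi$, set
\[
K^{(q)}(\Psi/\Psi'):=\big|\,n\mapsto\colim_{(W,Z)}K((U\times\square^n)\setminus Z\on W\setminus Z)\,\big|.
\]
The colimit is over the directed set of pairs of closed subsets $W\subset\Psi_n$ and $Z\subset\Psi'_n$ such that $W\setminus Z$ is $q$-good. Define $z^q(\Psi/\Psi')$ in the same way from the codimension $q$ cycles on $W\setminus Z$. For $\Phi/\emptyset$ we recover $K^{(q)}(X|D)$ and $z^q(X|D,\bullet)$.

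\begin{prop}\label{prop:loc}
Suppose that $A$ is an algebra over a local ring with infinite residue field. For families $\Psi''\subset\Psi'\subset\Psi$, the sequence
\[
K^{(q)}(\Psi'/\Psi'')\to K^{(q)}(\Psi/\Psi'')\to K^{(q)}(\Psi/\Psi')
\]
is a fiber sequence. The same holds for $z^q$.
\end{prop}

\begin{proof}
We first note that parameters can be specialized. Given finitely many $q$-good locally closed subsets of schemes $U\times\A^e\times\square^k$, there is $c\in A^e$ such that their fibers over $c$ are $q$-good. By induction, assume $e=1$. We need $c_1-c$ to be nonzero at the finitely many generic points of the intersections of our sets with the faces. The ring $A$ contains an infinite set whose differences are units, and each generic point excludes at most one element of this set. A generic map specializes to an admissible map.

By the octahedral axiom, we may assume $\Psi''=\emptyset$. By localization in $K$-theory, the cofiber of the first map is given by the same formula as $K^{(q)}(\Psi/\Psi')$, but using only the pairs in which $W$ itself is $q$-good. Consider the map on $\pi_j$ from this cubical spectrum to the one that uses all pairs. Let $M$ be its kernel or its cokernel. We must show that $M$ is acyclic.

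Inverse images under $\mu_i$ preserve $q$-good sets. So by Lemma \ref{lem:normal}, it suffices to show that an element $\xi\in M_n$ with zero faces is a boundary. Choose finitely many pairs $(W,Z)$ on which $\xi$ is represented and on which the vanishing of its faces holds. If $M$ is the kernel, include a pair on which $\xi$ becomes zero. Choose $H$ by Lemma \ref{lem:closure} for all of the resulting sets $W\setminus Z\subset U\times\square^n$. By Lemma \ref{lem:adapted}, we can write
\[
{\rm Id}=\gamma+\beta+\partial\eta
\]
modulo degenerate maps. Here $\eta$ is a combination of generic maps, $\beta$ is a combination of generic maps that factor through proper faces, and $\gamma$ is a combination of $H$-adapted maps.

Specialize the parameters so that the inverse images, under these maps, of those chosen sets $W$ and $W\setminus Z$ that are $q$-good remain $q$-good. Require the same of the closures given by Lemma \ref{lem:closure}. We can then pull back $\xi$, and we get $\xi=\gamma^*\xi+\beta^*\xi+\partial(\eta^*\xi)$ in the nondegenerate complex. We have $\beta^*\xi=0$ because the faces of $\xi$ vanish.

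Let $\phi$ occur in $\gamma$. For each chosen pair in $U\times\square^n$, the closure $W^\flat$ of $\phi^{-1}(W\setminus Z)$ is $q$-good. The pairs $(W^\flat,\phi^{-1}Z)$ and $(\phi^{-1}W,\phi^{-1}Z)$ define the same $K$-group. Hence the pull-back of a class on $(W,Z)$ comes from the smaller colimit, and so does the pull-back of a relation. So $\phi^*\xi=0$ in both cases, and $\xi$ is a boundary. The same argument applies to cycles, by \S\ref{sec:tower}.
\end{proof}

\subsection{The layers}

We use two theorems of Levine. Let $Y$ be smooth and affine over a field. Consider the closed subsets of $Y\times\Delta^l$ that have codimension $\geq q$ on every face. They define a simplicial spectrum $K^{(q)}(Y,\bullet)$ and Bloch's complex $z^q(Y,\bullet)$.
\begin{enumerate}
\item[(L1)] The cycle map $K^{(q)}(Y,\bullet)/K^{(q+1)}(Y,\bullet)\to z^q(Y,\bullet)$ is an equivalence after realization (\cite[\S6.4]{L3}).
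\item[(L2)] Neither realization changes if we also require codimension $\geq q$ on the products of the faces with finitely many given subvarieties of $Y$ (\cite[Theorem 2.6.2(2)]{L2}).
\end{enumerate}
Both statements pass to filtered limits along flat maps. In particular, the field need not be perfect.

\begin{thm}\label{thm:layers}
Let $X=\Spec A$ be regular and essentially of finite type over a local ring $B$, and let $D=V(f)$. Then $\cyc$ is an equivalence for all $q$.
\end{thm}

\begin{proof}
Suppose the residue field of $B$ is finite. For a prime $\ell$, choose a tower of finite \'etale local $B$-algebras of degrees $\ell^i$. Its union $B'$ is a noetherian local ring with infinite residue field. Both sides of $\cyc$ commute with this union. They have compatible push-forwards, and pull-back followed by push-forward is multiplication by the degree. So the theorem for $A\otimes_BB'$ implies that the kernel and cokernel of $\pi_*(\cyc)$ for $A$ are $\ell$-power torsion. Using two primes, we reduce to the case of an infinite residue field.

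Let $\Psi'$ be $\emptyset$ or $\Phi$. Let $\Psi^p$ be the union of $\Psi'$ with the fibers over all points of $U$ of codimension $\geq p$. Then $\Psi^0$ is everything, and $\Psi^p=\Psi'$ for large $p$. By Proposition \ref{prop:loc}, it suffices to prove that $\cyc$ is an equivalence for each $\Psi^p/\Psi^{p+1}$, for both choices of $\Psi'$.

For $x\in U$ of codimension $p$, let $Y_n$ be the complement of $\Psi'_n$ in the fiber $\square^n_{\kappa(x)}$. By Lemma \ref{lem:modulus}, it is a filtered intersection of affine open subsets. By d\'evissage, $K^{(q)}(\Psi^p/\Psi^{p+1})$ is the sum over $x$ of the realizations of the $K$-theory of $Y_\bullet$ with $(q-p)$-good supports. The same holds for cycles. So it is enough to treat $Y_\bullet$, for every $q$.

Let $K^{(q)}(n,l)$ be the $K$-theory of $Y_n\times\Delta^l$ with supports that have codimension $\geq q$ on all products of faces. Define $z^q(n,l)$ in the same way. For fixed $n$, the cycle map is an equivalence after realization in $l$, by (L1) and (L2). It remains to show that for fixed $l$, the pull-back $|K^{(q)}(\bullet,0)|\to|K^{(q)}(\bullet,l)|$ is an equivalence, and similarly for $z^q$.

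We check this on the cubical groups $\pi_j$. Restriction to a vertex of $\Delta^l$ is a left inverse. Since $Y_{n+1}\subset Y_n\times\square$, each $c\in\Delta^l(\kappa(x))$ gives maps
\[
Y_{n+1}\times\Delta^l\to Y_n\times\Delta^l,\qquad(y,t,z)\mapsto(y,c+t(z-c)).
\]
On $\{t=1\}$ this is the identity, and elsewhere the second component is a smooth function of $c$. The field $\kappa(x)$ is infinite. So for general $c$, these maps keep any finite number of given supports in good position. They give a homotopy from any finitely generated cubical subgroup to its pull-back from $Y_\bullet\times\{c\}$. This proves surjectivity on homology.
\end{proof}

\section{Filtered $K$-theory}\label{sec:fil}

From now on $D=\sum m_jD_j$ has simple normal crossing support. Until further notice, $X=\Spec A$, $D_j=V(\pi_j)$ and $f=\pi^m$. The rings $R_n$, which express the modulus condition, are usually singular. We realize them as the degree zero parts of regular graded rings, and compute the Hochschild homology of the graded modules.

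\subsection{The definition}

Let $S$ be a commutative ring graded by an abelian group $\Lambda$. We identify $S$ with the linear category that has objects $\lambda\in\Lambda$ and ${\rm Hom}(\lambda,\mu)=S_{\mu-\lambda}$. \emph{The symbols $K(S)$, $\THH(S)$ and $\HH(S)$ always refer to this category.} Thus $K(S)$ is the $K$-theory of graded projective modules. For ungraded rings we take $\Lambda=0$.

Suppose that $S$ is regular, and that homogeneous elements $s_1,\dots,s_r$ cut out a simple normal crossing divisor. Filter $S$ by the ideals $\Fil^aS=s^aS$, $a\in\N^r$. Give $\ov S=S/s^m$ the image filtration $s^aS/s^{\max(a,m)}S$. What follows applies to both $S$ and $\ov S$.

The cyclic bar construction in $\N^r$-filtered spectra, with the Day convolution, defines connective $S^1$-spectra $\Fil^a\THH(S)$. The Tate diagonal multiplies filtration degrees by $p$, so we have Frobenius maps
\[
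\Fil^a\THH(S)\to(\Fil^{pa}\THH(S))^{tC_p}.
\]
These make each $\Fil^a\THH(S)$ a cyclotomic spectrum. See \cite{Br} and \cite[Appendix A]{AMMN}; the construction is written there for one object and $r=1$, and it is the same in general.

For $P\subset\{1,\dots,r\}$, put $S/s_P=S/(s_j)_{j\in P}$. Taking the iterated cofiber $\Fil^0/\Fil^{e_j}$ in the directions $j\in P$ is a symmetric monoidal functor, and it takes $S$ to $S/s_P$. Hence $\Fil^\one\THH(S)$ is the total fiber of the cube $P\mapsto\THH(S/s_P)$. Let $\Fil^\one K(S)$ be the total fiber of $P\mapsto K(S/s_P)$. This is the multi-relative $K$-theory. Using the cyclotomic trace, define
\[
\Fil^mK(S):=\fib\big(\Fil^\one K(S)\to\TC(\Fil^\one\THH(S)/\Fil^m\THH(S))\big).
\]
For $S=A$ and $s_j=\pi_j$, this is $\Fil^DK(X)$.

\begin{lem}\label{lem:orbits}
Let $a\geq\one$ and $M=\Fil^a\THH/\Fil^{a+e_j}\THH$. Then there is a natural equivalence $\TC(M)\simeq\Sigma M_{hS^1}$.
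\end{lem}

\begin{proof}
Since $pa\geq a+e_j$, the Frobenius maps of $M$ are canonically null. By \cite[\S II.4]{NS}, $\TC(M)$ is then the fiber of the canonical map from $M^{hS^1}$ to the profinite completion of $M^{tS^1}$. It suffices to see that $M^{tS^1}$ is already complete.

The spectrum $M$ is a filtration step of the degree $a_j$ part of $\THH(S')$, where $S'$ is the associated graded in the direction $j$. Consider the map $S'\to S'[x]$ that multiplies the elements of degree $i$ by $x^i$. It is split by $x\mapsto1$. The degree $a_j$ part of the cyclic nerve of $\N$ is $S^1/C_{a_j}$. So $M$ is a retract of $M\otimes(S^1/C_{a_j})_+$, and $M^{tS^1}$ is a retract of $\Sigma M^{tC_{a_j}}$. The latter is complete because $M$ is bounded below.
\end{proof}

\subsection{A graded model of the cube}

Introduce variables $u_{ij}$ for $1\leq i\leq n$ and $1\leq j\leq r$, and write $u_i^a=\prod_ju_{ij}^{a_j}$. Grade $A[y_i,u_{ij}^{\pm1}]$ by $\Lambda_n=(\Z^r)^n$, using the exponents of the $u_{ij}$. Let $S_n$ be the $A$-subalgebra generated by the $u_{ij}$ and the elements
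\[
s_j=\pi_j\big/\textstyle\prod_iu_{ij},\qquad v_i=y_iu_i^m .
\]
The rings $S_n$ form a cubical object in filtered graded rings, with $S_0=A$. The face $\partial_i^\epsilon$ sends $y_i$ to $\epsilon$ and all $u_{ij}$ to $1$. The degeneracies are the inclusions; the one that adds the index $i$ sends $s_j$ to $s_ju_{ij}$. We have
\begin{equation}\label{eqn:fy}
fy_I=s^m\prod_{i\in I}v_i\prod_{i\notin I}u_i^m .
\end{equation}

\begin{lem}\label{lem:model}
\begin{enumerate}
\item We have $S_n=A[s,u,v]/(s_j\prod_iu_{ij}-\pi_j)_j$. This ring is regular, and the $s_j$ and $u_{ij}$ cut out a simple normal crossing divisor.
\item The degree zero parts of $S_n$ and $s^mS_n$ are $R_n$ and $J_n$.
\item We have $y_{n+1}\Fil^mS_n\subset\Fil^mS_{n+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be the quotient ring in (1), and fix a point of $\Spec S$. Let $E$ be the set of the variables $s_j$, $u_{ij}$ that vanish there, and let $P$ be the set of indices $j$ that occur in $E$. Near the point, $S/(E)$ is a localization of a polynomial ring over $A/\pi_P$, as we see by eliminating $s_j$ for $j\notin P$. So $E$ and the $r$ equations cut out a regular subscheme of codimension $|E|+r$ in $\Spec A[s,u,v]$. They are thus part of a regular system of parameters. In particular $S$ embeds in $S[u^{-1}]=A[y,u^{\pm1}]$, and (1) follows.

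The monomials of degree zero in $s,u,v$ are
\begin{equation}\label{eqn:w}
\pi^by^\alpha=s^b\prod_iu_i^{\,b-\alpha_im}v_i^{\alpha_i},\qquad\text{where }\alpha_im\leq b\text{ for all }i.
\end{equation}
This gives (2). Finally, multiplication by $y_{n+1}$ takes the generator $s^mu_{n+1}^m$ of $\Fil^mS_n$ to $s^mv_{n+1}$.
\end{proof}

\subsection{Hochschild homology of the model}

\begin{prop}\label{prop:HH}
\begin{enumerate}
\item The functor $\Fil^\one\THH/\Fil^m\THH$ takes the maps $A\to S_n\to\ov S_n$ to equivalences.
\item For $a\geq m$, we have $|\Fil^a\THH(\ov S_\bullet)|=0$.
\item For fixed $n$, the connectivity of $\Fil^a\THH(\ov S_n)$ tends to infinity with $\min_ja_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A^u=\Z[\pi_1,\dots,\pi_r]$ be a polynomial ring. The corresponding ring $S_n^u=\Z[s,u,v]$ is free over $A^u$. By Lemma \ref{lem:model}(1), we have $\Fil^aS_n=A\otimes^L_{A^u}\Fil^aS_n^u$. Since $\THH$ is symmetric monoidal, we get
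\begin{equation}\label{eqn:bc}
\Fil^a\THH(S_n)\simeq\THH(A)\otimes_{\THH(A^u)}\Fil^a\THH(S_n^u),
\end{equation}
and the same holds for $\ov S_n$. So we may assume $A=A^u$. The connectivity of a bounded below $\THH(\Z)$-module can be read off after base change to $\Z$. So we may also replace $\THH$ by the Hochschild complex $\HH$ over $\Z$.

Call the multidegree in $s_1,\dots,s_r$ the \emph{weight}. The cubical maps preserve it, and $\Fil^a\HH$ is the sum of the parts of weight $b\geq a$.

We first compare $S_n$ with $\ov S_n$. A basis of $\HH(S_n)$ in degree $k$ is given by the tuples $(\lambda;p_0,\dots,p_k)$, where $\lambda\in\Lambda_n$ and the $p_l$ are monomials whose product $w$ has degree zero. The kernel of $\HH(S_n)\to\HH(\ov S_n)$ is spanned by the tuples in which some $p_l$ is divisible by $s^m$. It has only weights $\geq m$. For each $k$ and each weight, it is contracted by multiplying the first such $p_l$ by $y_{n+1}$. So (1) and (2) follow from two claims about the part of $\HH(S_n)$ of weight $b\geq\one$: it is independent of $n$ if $b\not\geq m$, and it has zero realization if $b\geq m$.

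As in \cite{HM}, the tuples with a fixed product $w$ form a simplicial set $B_w$. Let $L_w$ be the free abelian group on the variables that divide $w$. It acts on $\Lambda_n$ by translation. Forgetting $p_0$ maps $B_w$ to the nerve of the action groupoid $\Lambda_n\ds L_w$. This map is a weak equivalence. Indeed, in each positive degree the cyclic nerve of $\N$ maps to $B\Z$ by a weak equivalence. Our map is the pull-back of a product of such maps along the covering $\Lambda_n\ds L_w\to BL_w$.

The weight $L_w\to\Z^r$ defines a $\Z^r$-covering $(\Lambda_n\times\Z^r)\ds L_w$ of this groupoid, compatibly with the cubical maps. It suffices to prove the two claims for the chains on these coverings, since we can then take homotopy orbits.

Write $w$ as in \eqref{eqn:w}. All $s_j$ divide $w$, and they act freely on $\Lambda_n\times\Z^r$ with quotient map $(\lambda_1,\dots,\lambda_n;\mu)\mapsto(\lambda_i+\mu)_i$. So the covering is equivalent to $\prod_iG_{\alpha_i}$, where
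\[
G_\alpha=\Z^r\ds L_{u^{b-\alpha m}v^\alpha}.
\]
Here $u_j$ acts by $e_j$ and $v$ acts by $m$. Since $b\geq\one$, the groupoid $G_0=\Z^r\ds\Z^r$ is contractible. Summing over the $w$ of weight $b$, we obtain the space $Y^n$, where $Y=\coprod_{\alpha m\leq b}G_\alpha$.

On $H_*(Y^n)$, the face $\partial_i^1$ forgets the $i$-th factor. The face $\partial_i^0$ does the same where $\alpha_i=0$, and it is zero elsewhere. A degeneracy inserts a factor $G_0$. If $b\not\geq m$, then $Y=G_0$, which proves the first claim. If $b\geq m$, then $G_1$ occurs in $Y$, and the cross product with a point of $G_1$ is a contraction. This proves the second claim.

For (3), write $\ov S=\ov S_n$. The group $\HH_k(\ov S)$ is the degree zero part of ${\rm Tor}_k^{\ov S\otimes\ov S}(\ov S[\Lambda_n],\ov S)$. Here $\ov S\otimes\ov S$ maps to the group ring $\ov S[\Lambda_n]$ by $x\otimes x'\mapsto xx'[\deg x']$. This Tor group is a finitely generated $\ov S[\Lambda_n]$-module. Suppose its generators have weights $\leq b$. The ring $\ov S[\Lambda_n]$ vanishes in weights $\geq m$, so the module vanishes in weights $\geq b+m$.
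\end{proof}

\subsection{Comparison with relative $K$-theory}\label{sec:error}

Put $E_n=\TC(\Fil^m\THH(\ov S_n))$.

\begin{prop}\label{prop:error}
\begin{enumerate}
\item There is a natural fiber sequence $K(S_n,s^m)\to\Fil^mK(S_n)\to E_n$.
\item For $a\geq m$, the spectrum $\TC(\Fil^a\THH(\ov S_n))$ is $2$-connective. For fixed $n$, its connectivity tends to infinity with $\min_ja_j$.
\item We have $|E_\bullet|=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $S=S_n$. The cubes that define $\Fil^\one K(S)$ and $\Fil^\one K(\ov S)$ differ only at $P=\emptyset$. With Proposition \ref{prop:HH}(1), this shows that the fiber of $\Fil^mK(S)\to\Fil^mK(\ov S)$ is $K(S,s^m)$. So (1) follows if the trace $\Fil^\one K(\ov S)\to\TC(\Fil^\one\THH(\ov S))$ is an equivalence.

The fiber $K^{\inf}$ of the trace is nil-invariant and satisfies excision for associative rings (\cite{DGM}, \cite[\S3]{LT}). The same holds for linear categories, as we see by adjoining a unit to $\bigoplus_{\lambda,\mu}{\rm Hom}(\lambda,\mu)$. By nil-invariance, we need the total fiber of $P\mapsto K^{\inf}(S/(s_1\cdots s_r,s_P))$ to vanish. This is clear for $r=1$. In general, the ideal $(s_r)$ of $S/(s_1\cdots s_r)$ maps isomorphically onto the ideal $(s_r)$ of $S/(s_1\cdots s_{r-1})$. By excision, our total fiber is the fiber of a map between the total fibers formed with $s_1,\dots,s_{r-1}$ for $S$ and for $S/s_r$. These vanish by induction.

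For (2), choose a chain $a=a^0<a^1<\cdots$ with steps of the form $e_j$, such that $\min_ja^i_j\to\infty$. By Proposition \ref{prop:HH}(3), $\Fil^a\THH(\ov S)$ is the limit of the quotients $\Fil^a/\Fil^{a^i}$, and this tower is eventually constant on each homotopy group. Homotopy orbits and homotopy fixed points commute with such limits, so $\TC$ does too. By Lemma \ref{lem:orbits}, it follows that $\TC(\Fil^a\THH(\ov S))$ is $(\nu+1)$-connective whenever all $\Fil^{a^i}\THH(\ov S)$ are $\nu$-connective. We may take $\nu=1$, since $\Fil^{a^i}\ov S=0$. By Proposition \ref{prop:HH}(3), we may take $\nu$ large when $\min_ja_j$ is large.

By Lemma \ref{lem:orbits} and Proposition \ref{prop:HH}(2), the map $|\TC(\Fil^a\THH(\ov S_\bullet))|\to|E_\bullet|$ is an equivalence for every $a\geq m$. By (2) and \S\ref{sec:basic}(b), the connectivity of its source is unbounded. This proves (3).
\end{proof}

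Both $K$ and $\THH$ satisfy Nisnevich descent and commute with filtered colimits of rings. By Lemma \ref{lem:orbits} and \eqref{eqn:bc}, so does $A\mapsto\Fil^mK(A)$. This functor depends only on the ideals $(\pi_j)$. For general $X$, it therefore extends to a Nisnevich sheaf of spectra $\Fil^DK$.

\section{The comparison theorem}\label{sec:comp}

Let $S'_n=(1+J_n)^{-1}S_n$, and let $L_n$ be the fiber of $K(S_n)\to K(S'_n)$. We regard graded modules as sheaves on $\Spec S_n$ that are equivariant for the torus $\mathbb{G}_m^{nr}$. Then $L_n$ is the colimit, over $h\in1+J_n$, of the equivariant $K$-theory with supports on $V(h)$. It is connective because $S_n$ is regular. We use localization, d\'evissage and homotopy invariance in equivariant $K$-theory \cite{Th}.

\subsection{$K$-theory of the model}

\begin{lem}\label{lem:constant}
The map $\Fil^mK(A)\to\Fil^mK(S_n)$ is an equivalence.
\end{lem}

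\begin{proof}
By Proposition \ref{prop:HH}(1), it suffices to treat $\Fil^\one K$. Stratify $\Spec S_n$ according to which $u_{ij}$ vanish. By Lemma \ref{lem:model}(1), the strata are regular and transversal to the divisors $V(s_j)$ and their intersections. So localization and d\'evissage give a finite filtration of $\Fil^\one K(S_n)$, whose quotients are the $\Fil^\one K$ of the strata.

On a stratum where $u_{ij}=0$, the $j$-th equation becomes $\pi_j=0$, and $s_j$ is a free variable. So $\Fil^\one K$ of this stratum vanishes by homotopy invariance. The open stratum has the ring $A[y,u^{\pm1}]$, whose graded modules are the $A[y]$-modules. Finally, $\Fil^\one K(A)\simeq\Fil^\one K(A[y])$, since all $A/\pi_P$ are regular.
\end{proof}

\begin{lem}\label{lem:boundary}
Inverting $f$ gives an equivalence $|L_\bullet|\to K(X|D)$.
\end{lem}

\begin{proof}
Graded modules over $S_n[1/f]$ are sheaves on $U\times\square^n$. By Lemma \ref{lem:modulus}, the fiber of our map is the realization of the $K$-theory with supports on the sets $V(h,f)$. By \eqref{eqn:fy}, the set $V(h)$ misses $V(s^m)$. So $V(h,f)=V(h)\cap B^1_n$, where $B_n^k$ is the locus on which at least $k$ of the functions $u_1^m,\dots,u_n^m$ vanish.

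The supports $V(h)\cap B_n^k$ define cubical spectra $L^k_\bullet$. These are connective and vanish for $n<k$, so $|L^k|$ is $k$-connective. It is thus enough to show that $|L^k/L^{k+1}|=0$ for $k\geq1$. By localization,
\[
L^k_n/L^{k+1}_n=\bigoplus_{|I|=k}\colim_hK\big(S_n[1/u_i^m]_{i\notin I}\on V(h,u_i^m)_{i\in I}\big).
\]
The faces $\partial_i^\epsilon$ with $i\in I$ vanish on the summand for $I$.

Let $i_0=\min I$. The substitution $y_{i_0}\mapsto y_{i_0}y_{n+1}$ defines a map of graded rings
\[
S_n[1/u_i^m]_{i\notin I}\to S_{n+1}[1/u_i^m]_{i\notin I},
\]
because $u_{n+1}^m$ is inverted in the target. It takes $J_n$ into $J_{n+1}$. So it maps the summand for $I$ in degree $n$ to the summand for $I$ in degree $n+1$. These maps commute with the faces and degeneracies in the first $n$ coordinates. At $y_{n+1}=1$ we get the identity. At $y_{n+1}=0$ the element $v_{i_0}$ goes to $0$. By \eqref{eqn:fy}, the image of $h$ is then congruent to $1$ modulo $u_{i_0}^m$, so the support becomes empty. Hence we have a contraction on each homotopy group.
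\end{proof}

The next lemma extends to all degrees the linear homotopy of matrices used for $K_1$ in \cite{IK2}.

\begin{lem}\label{lem:radical}
We have $K_0(S'_n,s^m)=0$ and $|\tau_{\geq0}K(S'_\bullet,s^m)|=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:model}(2), we have $S'_n/s^m=\ov S_n$. Moreover, a degree zero endomorphism of a graded free $S'_n$-module that is the identity modulo $s^m$ has unit determinant. So a homogeneous matrix over $S'_n$ is invertible as soon as it is invertible over $\ov S_n$. It follows that $S'_n\to\ov S_n$ is injective on $K_0$ and surjective on $K_1$. This gives the first claim.

Let $\sG_n$ be the groupoid whose objects are the finite sequences in $\Lambda_n$, and whose morphisms are the invertible homogeneous matrices over $S'_n$. Define $\ov\sG_n$ in the same way over $\ov S_n$. The two groupoids have the same isomorphism classes. By cofinality, $\tau_{\geq0}K(S'_n,s^m)$ is the fiber of the map between their group completions. Segal's construction builds the group completion from the suspension spectra of the powers of the nerve, using only colimits and shifts. So it suffices to show, for all $k$ and $l$, that the map of cubical sets
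\[
P_\bullet:=(N_l\sG_\bullet)^k\to Q_\bullet:=(N_l\ov\sG_\bullet)^k
\]
is a homology isomorphism.

This map is surjective in each degree. Let $P^{[e]}$ be the $(e+1)$-fold fiber product of $P$ over $Q$. An element of $P^{[e]}_n$ consists of tuples of matrices $g_0,\dots,g_e$ that agree modulo $s^m$. By Lemma \ref{lem:model}(3), the formula
\[
(g_0,\dots,g_e)\mapsto\big(g_0+y_{n+1}(g_i-g_0)\big)_{0\leq i\leq e}
\]
defines a map $P^{[e]}_n\to P^{[e]}_{n+1}$. It is a homotopy from the identity to a retraction onto the diagonal. So the simplicial object $e\mapsto|\Z P^{[e]}|$ is constant up to equivalence. Its colimit is $|\Z Q|$, because the \v{C}ech nerve of a surjection of sets is a resolution. Hence $|\Z P|\simeq|\Z Q|$.
\end{proof}

\begin{thm}\label{thm:main}
Let $X=\Spec A$ be regular, and let $D=\sum m_jD_j$ have simple normal crossing support, with all $D_j$ principal. There is an equivalence
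\[
K(X|D)\simeq\tau_{\geq0}\Fil^DK(X).
\]
It is compatible with \'etale pull-backs, and with the maps obtained by lowering the multiplicities $m_j\geq1$.
\end{thm}

\begin{proof}
We have the fiber sequences
\[
L_n\to K(S_n,s^m)\to K(S'_n,s^m)\qquad\text{and}\qquad K(S_n,s^m)\to\Fil^mK(S_n)\to E_n .
\]
In both, the last term has $\pi_0=0$. So they remain fiber sequences after we apply $\tau_{\geq0}$. We obtain
\[
K(X|D)\leftarrow|L_\bullet|\to|\tau_{\geq0}K(S_\bullet,s^m)|\to|\tau_{\geq0}\Fil^mK(S_\bullet)|\leftarrow\tau_{\geq0}\Fil^mK(A).
\]
The four maps are equivalences by Lemma \ref{lem:boundary}, Lemma \ref{lem:radical}, Proposition \ref{prop:error}(3) and Lemma \ref{lem:constant}, in this order. The subring $S_n\subset A[y,u^{\pm1}]$, its filtration and $J_n$ depend only on the ideals $(\pi_j)$. They are functorial in $A$, and they grow when $m$ decreases. This gives the compatibilities.
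\end{proof}

\subsection{The spectral sequence}

\begin{proof}[Proof of Theorem \ref{thm:A}]
In the affine case, take the spectral sequence of the tower $K^{(q)}(X|D)$. Theorem \ref{thm:layers} identifies the layers, and Theorem \ref{thm:main} identifies the abutment. It converges strongly because $K^{(q)}(X|D)$ is $(q-d)$-connective.

In general, sheafify the tower $K^{(q)}(-|D)$ in the chosen topology. Its stalks are its values on the local, or henselian local, rings. Indeed, a support and the function $h$ of Lemma \ref{lem:modulus} spread out to a neighborhood, and the finitely many excess components on the faces disappear when we shrink it. The same holds for $z^q(-|D,\bullet)$. By Theorem \ref{thm:layers}, the layers of the sheafified tower are the sheafified cycle complexes. Take global sections. The cohomological dimension is at most $d$, so the $q$-th term is $(q-2d)$-connective. We obtain a strongly convergent spectral sequence with the stated $E_2$-terms.

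By Theorem \ref{thm:main}, its abutment is the homotopy of $R\Gamma(X,\tau_{\geq0}\Fil^DK)$. For a local ring $A$, Proposition \ref{prop:error} gives
\[
\pi_{-1}\Fil^mK(A)=K_{-1}(A,f)={\rm coker}(K_0(A)\to K_0(A/f))=0.
\]
So the cofiber of $R\Gamma(X,\tau_{\geq0}\Fil^DK)\to\Fil^DK(X)$ has homotopy only in degrees $\leq-2$. This identifies the abutment for $n\geq0$.

Finally, let $\ell>n+2d+1$, and let $k$ be a primitive root modulo $\ell$. The Adams operation $\psi^k$ lifts to an endomorphism of the presheaf of spectra $K[1/k]$ on smooth $X$-schemes (\cite[\S5.3]{Ri}). So it acts on the tower localized at $\ell$. We have $\cyc\circ\psi^k=k^q\,\cyc$ by \cite[\S5]{GS}, so $\psi^k$ acts by $k^q$ on the homotopy of the $q$-th layer. Only the weights $0\leq q\leq n+2d$ occur in degrees $\leq n$, and differentials raise the weight. Since $k^e-1$ is a unit in $\Z_{(\ell)}$ for $0<e\leq n+2d$, all differentials into and out of degree $n$ vanish. For the same reason, the eigenspaces of $\psi^k$ split the filtration on $\pi_n$.
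\end{proof}

\section{Applications of Theorem \ref{thm:main}}

\subsection{Relative $K$-theory}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The map and its cofiber are given by Proposition \ref{prop:error}(1) with $n=0$. The map extends to all $X$ by descent. If $D=D_1$, then $\Fil^DK(X)=K(X,D)$ by definition.

For the last claim, we may assume by Mayer-Vietoris that $X=\Spec A$ and $D_j=V(\pi_j)$. For $N'\geq N$, the transition map between the cofibers factors as
\[
\TC(\Fil^{N'm}\THH(A/f^{N'}))\to\TC(\Fil^{N'm}\THH(A/f^{N}))\to\TC(\Fil^{Nm}\THH(A/f^{N})).
\]
By Proposition \ref{prop:error}(2), applied to $ND$, the connectivity of the middle term tends to infinity with $N'$. So the homotopy groups of the cofibers are pro-zero.
\end{proof}

\subsection{Raising the modulus}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $B=A/\pi$. The associated graded ring of $A$ is $B[x]$. Hence
\[
\Fil^a\THH(A)/\Fil^{a+1}\THH(A)\simeq\THH(B)\otimes(S^1/C_a)_+ .
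\]
By Lemma \ref{lem:orbits}, the cofiber of $\Fil^{a+1}K(A)\to\Fil^aK(A)$ is $\Sigma\THH(B)_{hC_a}$. It is $1$-connective, so Theorem \ref{thm:main} gives a fiber sequence
\[
K(X|(a+1)D)\to K(X|aD)\to\Sigma\THH(B)_{hC_a}.
\]
Now take the cofiber of the two coniveau towers, and apply Theorem \ref{thm:layers}.
\end{proof}

\subsection{Multivariate additive higher Chow groups}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $A=k[t_1,\dots,t_r]$ and $\pi_j=t_j$. By homotopy invariance, $\Fil^\one K(A)=0$. With Theorem \ref{thm:A}, this proves the first claim. It also shows that $\Fil^mK(A)=\Sigma^{-1}\TC(M)$, where $M$ is the part of $\THH(A)$ in the multidegrees $a\geq\one$ with $a\not\geq m$.

Let ${\rm char}(k)=0$. Then $M$ is rational, so $\TC(M)=M^{hS^1}$. By the proof of Lemma \ref{lem:orbits}, $M^{tS^1}$ is profinitely complete, hence zero. So $\Fil^mK(A)=M_{hS^1}$. Its homotopy groups are the parts of the cyclic homology ${\rm HC}_n(A/\Q)$ in these multidegrees. The de Rham complex of $A$ is exact in every nonzero multidegree. So the Hochschild-Kostant-Rosenberg theorem gives ${\rm HC}_n(A/\Q)_a=(\Omega^n_{A/\Z}/d\Omega^{n-1}_{A/\Z})_a$. We conclude by Theorem \ref{thm:A}.
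\end{proof}

\begin{remk}
In characteristic $0$, Theorem \ref{thm:D} conflicts with the surjection $\CH^1(\A^r|D_\one,1)\to k$ asserted in \cite[\S5.2]{KP}. The chains $V(1-at_1\cdots t_ry_1)$ used there are not closed when $a\neq0$. Their face at $y_1=1$ is a nonzero divisor in degree $0$, where there are no degenerate cycles.
\end{remk}

\begin{thebibliography}{99}

\bibitem{AL} W. Adams, P. Loustaunau, {\sl An introduction to Gr\"obner bases\/}, Grad. Stud. Math., {\bf 3}, Amer. Math. Soc., 1994.

\bibitem{AMMN} B. Antieau, A. Mathew, M. Morrow, T. Nikolaus, {\sl On the Beilinson fiber square\/}, Duke Math. J., {\bf 171}, (2022), 3707--3806.

\bibitem{Bi} F. Binda, {\sl A cycle class map from Chow groups with modulus to relative $K$-theory\/}, Doc. Math., {\bf 23}, (2018), 407--444.

\bibitem{BS} F. Binda, S. Saito, {\sl Relative cycles with moduli and regulator maps\/}, J. Inst. Math. Jussieu, {\bf 18}, (2019), 1233--1293.

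\bibitem{Bl} S. Bloch, {\sl The moving lemma for higher Chow groups\/}, J. Algebraic Geom., {\bf 3}, (1994), 537--568.

\bibitem{BE} S. Bloch, H. Esnault, {\sl The additive dilogarithm\/}, Doc. Math., {\bf Extra Vol.}, (2003), 131--155.

\bibitem{Br} M. Brun, {\sl Filtered topological cyclic homology and relative $K$-theory of nilpotent ideals\/}, Algebr. Geom. Topol., {\bf 1}, (2001), 201--230.

\bibitem{DK} R. K. Dennis, M. Krusemeyer, {\sl $K_2(A[X,Y]/(XY))$, a problem of Swan, and related computations\/}, J. Pure Appl. Algebra, {\bf 15}, (1979), 125--148.

\bibitem{DGM} B. Dundas, T. Goodwillie, R. McCarthy, {\sl The local structure of algebraic $K$-theory\/}, Springer, 2013.

\bibitem{EM} E. Elmanto, M. Morrow, {\sl Motivic cohomology of equicharacteristic schemes\/}, arXiv:2309.08463.

\bibitem{FS} E. Friedlander, A. Suslin, {\sl The spectral sequence relating algebraic $K$-theory to motivic cohomology\/}, Ann. Sci. \'Ecole Norm. Sup., {\bf 35}, (2002), 773--875.

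\bibitem{GS} H. Gillet, C. Soul\'e, {\sl Intersection theory using Adams operations\/}, Invent. Math., {\bf 90}, (1987), 243--277.

\bibitem{GK} R. Gupta, A. Krishna, {\sl Zero-cycles with modulus and relative $K$-theory\/}, arXiv:1906.08536.

\bibitem{HM} L. Hesselholt, I. Madsen, {\sl On the $K$-theory of finite algebras over Witt vectors of perfect fields\/}, Topology, {\bf 36}, (1997), 29--101.

\bibitem{IK1} R. Iwasa, W. Kai, {\sl Chern classes with modulus\/}, arXiv:1611.07882.

\bibitem{IK2} R. Iwasa, W. Kai, {\sl Isomorphisms up to bounded torsion between relative $K_0$-groups and Chow groups with modulus\/}, arXiv:1811.04675.

\bibitem{KS} M. Kerz, S. Saito, {\sl Chow group of $0$-cycles with modulus and higher dimensional class field theory\/}, Duke Math. J., {\bf 165}, (2016), 2811--2897.

\bibitem{KL} A. Krishna, M. Levine, {\sl Additive higher Chow groups of schemes\/}, J. Reine Angew. Math., {\bf 619}, (2008), 75--140.

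\bibitem{KP} A. Krishna, J. Park, {\sl A module structure and a vanishing theorem for cycles with modulus\/}, arXiv:1412.7396.

\bibitem{KPe} A. Krishna, P. Pelaez, {\sl Motivic spectral sequence for relative homotopy $K$-theory\/}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5), {\bf 21}, (2020), 411--447.

\bibitem{LT} M. Land, G. Tamme, {\sl On the $K$-theory of pullbacks\/}, Ann. of Math., {\bf 190}, (2019), 877--930.

\bibitem{L1} M. Levine, {\sl Techniques of localization in the theory of algebraic cycles\/}, J. Algebraic Geom., {\bf 10}, (2001), 299--363.

\bibitem{L2} M. Levine, {\sl Chow's moving lemma and the homotopy coniveau tower\/}, $K$-Theory, {\bf 37}, (2006), 129--209; arXiv:math/0510201.

\bibitem{L3} M. Levine, {\sl The homotopy coniveau tower\/}, J. Topol., {\bf 1}, (2008), 217--267.

\bibitem{NS} T. Nikolaus, P. Scholze, {\sl On topological cyclic homology\/}, Acta Math., {\bf 221}, (2018), 203--409.

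\bibitem{P} J. Park, {\sl Regulators on additive higher Chow groups\/}, Amer. J. Math., {\bf 131}, (2009), 257--276.

\bibitem{Ri} J. Riou, {\sl Algebraic $K$-theory, $\A^1$-homotopy and Riemann-Roch theorems\/}, J. Topol., {\bf 3}, (2010), 229--264.

\bibitem{R} K. R\"ulling, {\sl The generalized de Rham-Witt complex over a field is a complex of zero-cycles\/}, J. Algebraic Geom., {\bf 16}, (2007), 109--169.

\bibitem{RS} K. R\"ulling, S. Saito, {\sl Higher Chow groups with modulus and relative Milnor $K$-theory\/}, Trans. Amer. Math. Soc., {\bf 370}, (2018), 987--1043.

\bibitem{Si} A. Sikora, {\sl Topology on the spaces of orderings of groups\/}, Bull. London Math. Soc., {\bf 36}, (2004), 519--526.

\bibitem{Te} J. Tevelev, {\sl Compactifications of subvarieties of tori\/}, Amer. J. Math., {\bf 129}, (2007), 1087--1104.

\bibitem{Th} R. Thomason, {\sl Algebraic $K$-theory of group scheme actions\/}, in Algebraic topology and algebraic $K$-theory, Ann. of Math. Stud., {\bf 113}, (1987), 539--563.

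\end{thebibliography}
\end{document}
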